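\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\newcommand{\qed}{\hfill$\blacksquare$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Approach to equilibrium by repeated interactions:\\
the ergodic hypothesis for a disordered chiral Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
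\maketitle

\begin{abstract}
A chiral Fermi gas flows through a random array of impurities, each of which
interacts with successive portions of the gas. The system is closed, its
Hamiltonian is time independent and of finite range, and the coupling constants
are fixed. We prove the ergodic hypothesis for this system: every homogeneous
stationary state of finite energy is a mixture of equilibrium states. We also
show that every initial state of bounded energy density becomes locally close to
such a mixture, at most positions and most times, after a time independent of
the size of the array. The results apply to an explicit pair of one--body and
two--body impurities, mixed in any positive proportions.
\end{abstract}

\section{Introduction}

This introduction describes the model, the three theorems and the mechanism
behind them.

In the repeated interaction systems of Bruneau, Joye and Merkli \cite{BJM}, a
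small system meets the elements of an infinite chain one after the other and is
driven to an asymptotic state. The elements are independent and, for the
thermodynamic results, they are prepared in equilibrium. Equilibrium thus enters
as an assumption on the chain. We ask whether the interactions can produce it.
Let the chain be in an arbitrary state, and let it pass a whole row of small
systems, with no reservoir and no external driving. Does it become thermal?

We study this question for a continuous chain, the chiral Fermi gas. The formal
Hamiltonian is
\begin{equation}
H=\int a^*(x)(-\ii\partial_x)a(x)\,\dd x+\sum_{n\in\Z}\sigma_n(V_{g_n}).
\label{H}
\end{equation}
Here $\sigma_n$ is the translation by $n$, the $V_i$ are finitely many
interactions localized in $(0,1)$, and the labels $g_n$ are drawn independently,
once and for all. Seen from the moving gas, each impurity sweeps along the line
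and acts on one portion after another, as in a continuous repeated interaction
system \cite{AP}. The basic example has two types of impurities,
\begin{equation}
V_1=\lambda_1\,a^*(\varphi)a(\varphi),\qquad
V_2=\lambda_2\,a^*(\varphi_1)a^*(\varphi_2)a(\varphi_2)a(\varphi_1),
\label{ex}
\end{equation}
with $0<|\lambda_1|<1/2$ and $0<|\lambda_2|<1/12$. No weak coupling, low density
or mean field limit is taken.

\medskip
{\bf Stationary states.\ } The ergodic, or Boltzmann, hypothesis for an infinite
system asserts that its homogeneous stationary states are mixtures of
equilibrium states. In a random medium, a homogeneous state is a family of
states $\Omega^g$ which is covariant under simultaneous translation of the gas
and of the medium. Theorem \ref{thm1} says that every such family of stationary
states of \eqref{H} with finite energy has the form
\begin{equation}
\Omega^g=\int\Omega^g_{\beta,\mu}\,\dd\nu(\beta,\mu),
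\label{mix}
\end{equation}
where $\Omega^g_{\beta,\mu}$ is the equilibrium state of the interacting system
at inverse temperature $\beta\in(0,\infty]$ and chemical potential $\mu$. We
assume nothing about the entropy or the decay of correlations of $\Omega^g$.
Inhomogeneous stationary states also exist, since one may inject any steady flow
at the origin. By Theorem \ref{thm2}, all those of finite energy approach the
set of mixtures \eqref{mix} along the array.

\medskip
{\bf Approach to equilibrium.\ } Theorem \ref{thm3} concerns the Schr\"odinger
evolution in a long finite array. The initial vector is arbitrary, subject to a
bound on its energy per unit length, and it may depend on the medium. At most
positions and most times, the local state is close to a mixture \eqref{mix}. The
state itself is averaged neither over time nor over the disorder.

\medskip
{\bf Information \& stability.\ } Nothing travels upstream from one impurity to
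another, so we can use the position as the evolution parameter. A steady flow is
a translation invariant state $\omega$ of the free gas, and an impurity turns it
into $\omega\circ S_{g_n}$, where $S_{g_n}$ is a scattering automorphism. This
evolution conserves the energy of the flow exactly.

Suppose that, in a homogeneous stationary state, the flow depended on the
medium. By homogeneity it would then contain a fixed amount of information about
each of $N$ consecutive impurities. Scattering is reversible and spreads
observables at a finite speed, so all of this information could be read in a
piece of the flow of length $O(N)$. However, the expectation values of a steady
flow of finite energy can carry only $o(N)$ bits in such a piece. Hence the flow
does not depend on the medium, and it is invariant under every $S_i$ separately.
Invariance under $S_1$ forces it to be a mixture of quasi--free states.
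Invariance under $S_2$ forces these to be Fermi--Dirac states.

The proof needs both chirality and disorder, so it says nothing about periodic
arrays. It gives no rate of convergence. It also does not determine the measure
$\nu$ reached from a given initial state, and in particular does not show that
this measure is a point mass.

\bigskip
The ergodic hypothesis is the main assumption in the derivation of the Euler
equations from quantum dynamics \cite{NY}. For classical lattice systems it has
been proved after adding noise to the dynamics \cite{FFL}. The related problem
of approach to equilibrium is formulated for infinite quantum systems in
\cite{JPT}, and conditional criteria are given in \cite{JPS}. Unconditional
results are known for free fermions, which approach quasi--free but in general
non--thermal states \cite{LR2}, and for Clifford automata, which heat to
infinite temperature \cite{KR}. We know of no published proof of the hypothesis
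for an interacting quantum Hamiltonian of finite range. Chiral fermions with
inhomogeneous interactions model quantum Hall edges, where relaxation has been
measured \cite{S} and studied by kinetic theory \cite{LNB}. The array may also
be viewed as an interacting quantum version of the Kac ring \cite{K}.

Several ingredients have well--known ancestors. That stability under local
perturbations characterizes equilibrium is the idea of \cite{HKT}. There
stability is a hypothesis, accompanied by clustering assumptions, while here it
is derived from the dynamics. Scattering theory for a weak local interaction of
fermions goes back to \cite{BM}, and our commutator estimate is of
Lieb--Robinson type, see \cite{GNRS}. The passage from stationarity to
invariance is what Furstenberg calls stiffness \cite{F}. Our proof of it rests
on the affinity of the mean entropy \cite{LR1} and is related to the entropy
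decrement argument of \cite{T}. The exchange of space and time is familiar from
dual--unitary circuits \cite{BKP}.

\section{Model \& Results}

\subsection{The chiral gas and its impurities}

Let $\fh=L^2(\R)$ and let $\fA$ be the CAR algebra over $\fh$, with $a^*(f)$
linear in $f$. The symbol $a^\#$ stands for $a$ or $a^*$. We write $\fA(I)$ for
the subalgebra generated by the $a(f)$ with $f\in L^2(I)$, and call an element
{\it local} if it lies in $\fA(I)$ for some bounded $I$. Translations act by
$\sigma_x(a(f))=a(f_x)$, where $f_x=f(\cdot-x)$. The free dynamics is
$\tau^t=\sigma_{-t}$. Functions of the momentum $k$ act on $\fh$ as multipliers
of the unitary Fourier transform $\hat f$. Limits of automorphisms are
understood pointwise in norm, and limits of states in the weak$^*$ sense.

We call a translation invariant state $\omega$ a {\it beam}. It has a symbol
$0\le\rho(k)\le1$, defined by $\omega(a^*(f)a(f'))=\scp{f'}{\rho f}$, and an
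{\it energy} (per unit length, relative to the Fermi sea)
\begin{equation}
e(\omega)=\frac1{2\pi}\int k\,\big(\rho(k)-1_{k<0}\big)\,\dd k
=\sup_{f_\pm}\ \omega\big(a^*(f_+)a(f_+)+a(f_-)a^*(f_-)\big).
\label{energy}
\end{equation}
The supremum is over all $f_\pm\in\fh$ with
$2\pi|\hat f_\pm(k)|^2\le\max(\pm k,0)$. The energy takes values in
$[0,\infty]$, is lower semicontinuous, and commutes with averaging over
$\omega$. Let $\omega_\rho$ be the gauge invariant quasi--free beam with symbol
$\rho$. We write $\omega_{\beta,\mu}$ if
$\rho(k)=(1+\e^{\beta(k-\mu)})^{-1}$, and $\omega_{\infty,\mu}$ if
$\rho=1_{k<\mu}$. Let $\cK$ be the set of mixtures
$\int\omega_{\beta,\mu}\,\dd\nu$, where $\nu$ is a probability measure on
$(0,\infty]\times\R$.

Fix $0<\epsilon<1/2$. An {\it impurity} is a selfadjoint finite sum
\begin{equation}
V=\sum_\alpha v_\alpha\,c_{\alpha,1}\cdots c_{\alpha,d_\alpha},\qquad
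c_{\alpha,i}=a^\#(\varphi_{\alpha,i}),\quad d_\alpha\ge2,
\label{V}
\end{equation}
in which each monomial has as many creation as annihilation operators, and the
$\varphi_{\alpha,i}$ are smooth unit vectors supported in
$[\epsilon,1-\epsilon]$. We take impurities $V_i$ indexed by a finite set
$\mathcal I\supset\{0,1,2\}$, with $V_0=0$, and we assume that each of them
satisfies
\begin{itemize}
\item[\bf (A)] $\eta(V):=\sum_\alpha|v_\alpha|\,d_\alpha(d_\alpha-1)<1$.
\end{itemize}
For $W=W^*\in\fA$ we denote by $\tau_W^t$ the perturbation of $\tau^t$ by $W$.

\begin{proposition}
\label{prop1}
The limit $S_i=\lim_{t\to\infty}\tau^{-t}\circ\tau_{V_i}^{2t}\circ\tau^{-t}$
exists. It is an automorphism commuting with translations and gauge
transformations, and $e(\omega\circ S_i)=e(\omega)$ for every beam $\omega$.
There is a $v<\infty$ such that for every $A\in\fA$
\begin{equation}
\lim_{N\to\infty}\ \sup_R\ {\rm dist}\big(R(A),\fA([-vN,vN])\big)=0,
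\label{cone}
\end{equation}
where $R$ runs over the products of at most $N$ factors $S_i^{\pm1}$.
\end{proposition}

An {\it array} is a point $g$ of the compact space $\cD=\mathcal I^\Z$. The shift
is $(\theta g)_n=g_{n+1}$.

\begin{proposition}
\label{prop2}
For every array, the dynamics perturbed by $\sum_{-N\le n<N}\sigma_n(V_{g_n})$
converges as $N\to\infty$ to a dynamics $\alpha_g^t$. There are automorphisms
$\Xi_g$, commuting with gauge transformations and continuous in $g$, such that
\begin{equation}
\Xi_g\circ\alpha_g^t=\tau^t\circ\Xi_g,\qquad
\Xi_g\circ\sigma_1=S_{g_0}\circ\sigma_1\circ\Xi_{\theta g}.
\label{Xi}
\end{equation}
They act trivially on $\fA([-\epsilon,\epsilon])$, and for every integer
$K\ge1$:
\begin{itemize}
\item[\rm (a)] if $g_0=\cdots=g_{K-1}=0$, then $\Xi_g$ acts trivially on
$\fA([0,K])$;
\item[\rm (b)] if $A\in\fA([-2\epsilon K,0])$, then $\Xi_g^{-1}(A)$ depends only
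on $g_{-K},\dots,g_{-1}$.
\end{itemize}
\end{proposition}

By \eqref{Xi}, the stationary states of $\alpha_g$ are the states
$\Omega=\omega\circ\Xi_g$ where $\omega$ is a beam. This beam describes the gas
crossing the origin. We call $e(\omega)$ the energy of $\Omega$; it is the
energy current carried by $\Omega$. The beam crossing the point $n\ge1$ is
\begin{equation}
\omega\circ S_g^{(n)},\qquad S_g^{(n)}=S_{g_0}\circ\cdots\circ S_{g_{n-1}}.
\label{Sn}
\end{equation}

For $\beta<\infty$, $\omega_{\beta,\mu}$ is the unique $(\beta,\mu)$--KMS state
of the free gas \cite[Section 5.2.4]{BR}. Therefore
$\omega_{\beta,\mu}\circ S_i=\omega_{\beta,\mu}$, and
\[
\Omega^g_{\beta,\mu}=\omega_{\beta,\mu}\circ\Xi_g
\]
is the unique $(\beta,\mu)$--KMS state of $\alpha_g$. Letting $\beta\to\infty$
we get $\omega_{\infty,\mu}\circ S_i=\omega_{\infty,\mu}$ and the zero
temperature states $\Omega^g_{\infty,\mu}$.

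Let $\Pb$ be a measure on $\cD$ under which the $g_n$ are independent and
identically distributed. We say that $S_i$ is {\it elastic} if
$S_i(a^*(f))=a^*(sf)$ for some multiplier $s$. Our assumption on the
effectiveness of the impurities is the following.
\begin{itemize}
\item[\bf (E)] The labels $1$ and $2$ have positive probability. $S_1$ is
elastic with $s=\e^{\ii\vartheta}$, where $\vartheta\not\equiv0$ is real
analytic, does not change sign, and tends to $0$ at $\pm\infty$. $S_2$ is not
elastic.
\end{itemize}
The last requirement is necessary for our results, since elastic scattering
preserves every $\omega_\rho$.

\subsection{Stationary states}

Conditions (A) and (E) are in force for the rest of this section.

\begin{theorem}
\label{thm1}
Let $g\mapsto\Omega^g$ be measurable. Suppose that, $\Pb$--almost surely,
$\Omega^g$ is a stationary state of $\alpha_g$ with finite energy and
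$\Omega^{\theta g}=\Omega^g\circ\sigma_1$. Then there is a probability measure
$\nu$ on $(0,\infty]\times\R$, independent of $g$, such that
$\Omega^g=\int\Omega^g_{\beta,\mu}\,\dd\nu$ almost surely.
\end{theorem}

The next two results concern a single array. We call $g$ {\it typical} if
$\frac1N\sum_{n=0}^{N-1}\delta_{\theta^ng}\to\Pb$ weakly. Almost every $g$ is
typical. Choose a dense sequence $(A_j)$ in the unit ball of $\fA$, and metrize
the state space by $d(\psi,\psi')=\sum_j2^{-j}|\psi(A_j)-\psi'(A_j)|$. The
distance of a state $\Omega$ from equilibrium near the point $n$ is
\begin{equation}
\Delta_n(\Omega,g)=\inf_\nu\ d\Big(\Omega\circ\sigma_n,
\int\Omega^g_{\beta,\mu}\circ\sigma_n\,\dd\nu(\beta,\mu)\Big).
\label{Delta}
\end{equation}

\begin{theorem}
\label{thm2}
Let $g$ be typical and $E<\infty$. Then
\[
\lim_{N\to\infty}\ \sup_\Omega\ \frac1N\sum_{n=0}^{N-1}\Delta_n(\Omega,g)=0,
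\]
where $\Omega$ runs over all stationary states of $\alpha_g$ with energy at most
$E$.
\end{theorem}

{\it Remarks.\ } 1) The state is chosen after the array. Even a beam tailored to
the impurities it will meet cannot stay out of equilibrium at a positive
fraction of the positions.

2) Typical arrays can be written down. If the labels $1$ and $2$ have
probability $1/2$ each, one may use the binary digits of any normal number.

\subsection{Approach to equilibrium}

We represent $\fA$ on the Fock space of particles and holes, which is the GNS
space of $\omega_{\infty,0}$. The free dynamics is generated by
$H_0=\dd\Gamma(|k|)\ge0$. Let $g^N$ be the array which equals $g$ on
$\{0,\dots,N-1\}$ and $0$ elsewhere. Its dynamics is generated by the
selfadjoint operator $H_N=H_0+\sum_{n=0}^{N-1}\sigma_n(V_{g_n})$.

\begin{theorem}
\label{thm3}
Let $g$ be typical, $E<\infty$ and $\delta>0$. There is an $M<\infty$ with the
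following property. Let $N,T\ge M$, let $\Psi$ be any unit vector with
$\scp{\Psi}{H_0\Psi}\le E(N+T)$, and let $\Omega_t$ be the state given by the
vector $\e^{-\ii tH_N}\Psi$. Then
\begin{equation}
\frac1{NT}\sum_{n=0}^{N-1}\int_0^T\Delta_n(\Omega_t,g^N)\,\dd t\le\delta.
\label{app}
\end{equation}
\end{theorem}

{\it Remark.\ } There is no relation between $N$ and $T$. For $N\gg T$ the
theorem describes relaxation in the bulk, in a time independent of the volume.
For $T\gg N$ it describes a sample fed by an arbitrary, possibly time dependent,
incoming flow.

\subsection{Information, stability and their relation}

The theorems rest on four propositions about beams. We need the first three also
for two copies of the gas. Let $\fA_2$ be the CAR algebra over $\fh\oplus\fh$,
with fields $a_1,a_2$. It is the graded tensor product of two copies of $\fA$,
and we let $\sigma_x$ and $S_i$ act on both copies. A beam on $\fA_2$ is a
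translation invariant state, and its energy is the sum of the energies of its
two restrictions. We denote by $\|\cdot\|_L$ the norm of the restriction of a
functional to the algebra of the interval $[-L,L]$.

\begin{proposition}
\label{prop3}
Let $\omega$ be a random beam on $\fA$ or $\fA_2$ with $\E\,e(\omega)<\infty$.
Let $(\cF_j)_{j\ge0}$ be increasing $\sigma$--algebras and put
$\omega_j=\E[\omega|\cF_j]$. Then
\[
\lim_{L\to\infty}\frac1L\sum_{j\ge0}\E\,\|\omega_{j+1}-\omega_j\|_L^2=0.
\]
\end{proposition}

\begin{proposition}
\label{prop4}
Let $g\mapsto\omega^g$ be a measurable family of beams on $\fA$ or $\fA_2$ with
$\E\,e(\omega^g)<\infty$ and $\omega^{\theta g}=\omega^g\circ S_{g_0}$ almost
surely. Then $\omega^g$ is almost surely equal to one beam $\omega$, and
$\omega\circ S_1=\omega\circ S_2=\omega$.
\end{proposition}

\begin{proposition}
\label{prop5}
A beam on $\fA$ or $\fA_2$ which is invariant under $S_1$ is a mixture of gauge
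invariant quasi--free beams.
\end{proposition}

\begin{proposition}
\label{prop6}
A beam on $\fA$ of finite energy which is invariant under $S_1$ and $S_2$
belongs to $\cK$.
\end{proposition}

\section{Example}

Let $\varphi$ be a unit vector and $\varphi_1,\varphi_2$ an orthonormal pair,
all smooth and supported in $[\epsilon,1-\epsilon]$. Let $V_1,V_2$ be given by
\eqref{ex}. The first impurity is a one--body scatterer. The second is a
density--density interaction between two orbitals.

\begin{theorem}
\label{thm4}
Suppose that $0<|\lambda_1|<1/2$ and $0<|\lambda_2|<1/12$, and that both labels
have positive probability. Then {\rm (A)} and {\rm (E)} hold, and so do Theorems
\ref{thm1}, \ref{thm2} and \ref{thm3}.
\end{theorem}

Thus one may start from the periodic array of interactions $V_2$ and replace an
arbitrarily small fraction of them, at random, by arbitrarily weak scatterers
$V_1$. Any further types satisfying (A) may be mixed in.

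\section{Proofs}

From now on $[\cdot,\cdot]$ is the graded commutator, and {\it homogeneous} means
even or odd. A {\it field} is an operator $a^*(f)+a(f')$. A {\it Majorana family}
consists of selfadjoint fields with $[\gamma_i,\gamma_j]=2\delta_{ij}$.

We use the following consequences of graded asymptotic abelianness
\cite[Section 4.3 and Example 5.2.21]{BR}. Beams are even. For an abelian group
of automorphisms containing the translations, each invariant state has a unique
decomposition into extremal invariant states. An invariant state is extremal if
and only if its GNS vector spans the space of invariant vectors. In particular,
gauge invariant quasi--free beams are extremal among beams, because Wick's rule
and the Riemann--Lebesgue lemma give
$\omega(A\sigma_x(B))\to\omega(A)\omega(B)$.

\subsection{Proofs of Theorems \ref{thm1}, \ref{thm2}, \ref{thm3}}

{\it Proof of Theorem \ref{thm1}.\ } By \eqref{Xi}, the beams
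$\omega^g=\Omega^g\circ\Xi_g^{-1}$ satisfy
$\omega^{\theta g}=\omega^g\circ S_{g_0}$. Their energy is shift invariant by
Proposition \ref{prop1}, hence almost surely a finite constant. Now apply
Propositions \ref{prop4} and \ref{prop6}. \qed

\medskip
For the other two theorems, let $\mathcal S$ be the compact space of all states
on $\fA$, and define $\Theta(g,\psi)=(\theta g,\psi\circ S_{g_0})$ on
$\cD\times\mathcal S$.

\begin{lemma}
\label{lem}
Let $\Q$ be a probability measure on $\cD\times\mathcal S$ with first marginal
$\Pb$. Suppose that $\Q$ is invariant under $\Theta$ and under all maps
$(g,\psi)\mapsto(g,\psi\circ\sigma_x)$, and that the beam $\E\psi$ has finite
energy. Then $\psi\in\cK$ almost surely.
\end{lemma}

{\it Proof.\ } We first show that $\psi$ is even. Let $A$ be odd, selfadjoint
and local. For large $\ell$ the operators $\sigma_{j\ell}(A)$ anticommute, so
$\|\sum_jt_j\sigma_{j\ell}(A)\|^2\le\|A\|^2\sum_jt_j^2$ for real $t_j$. Hence
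$\sum_j\psi(\sigma_{j\ell}(A))^2\le\|A\|^2$. All terms have the same
expectation, so they vanish almost surely.

Next we show that $\psi$ is a beam. The graded product $\psi\otimes\psi$ is a
state on $\fA_2$. By the invariances of $\Q$, the family
$\E[\psi\otimes\psi\,|\,g]$ satisfies the hypotheses of Proposition
\ref{prop4}. By Proposition \ref{prop5},
$\E[\psi\otimes\psi]=\int\omega\,\dd m(\omega)$, with $m$ concentrated on gauge
invariant quasi--free beams. For $X=a_1^*(f)a_2(f)$, clustering gives
\[
\int|\omega(X)|^2\,\dd m=\lim_{x\to\infty}\E\,(\psi\otimes\psi)(X^*\sigma_x(X))
=\lim_{x\to\infty}\E\big[\psi(a(f)a^*(f_x))\,\psi(a^*(f)a(f_x))\big]=0,
\]
since $f_x\to0$ weakly. So the $2\times2$ symbol of $m$--almost every $\omega$
is diagonal. Such an $\omega$ is invariant under translations of the second copy
alone. For even selfadjoint $A$ we obtain
$\E[\psi(A)\psi(\sigma_x(A))]=\E[\psi(A)^2]$, and therefore
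$\E\,|\psi(A)-\psi(\sigma_x(A))|^2=0$. By separability, $\psi$ is almost surely
a beam.

Finally, Propositions \ref{prop4} and \ref{prop6}, applied to $\E[\psi|g]$, show
that $\E\psi\in\cK$. By uniqueness, the extremal decomposition of $\E\psi$ is
the average of those of the beams $\psi$. The former is concentrated on the
states $\omega_{\beta,\mu}$, hence so are almost all of the latter. \qed

\medskip
The function
$F(g,\psi)=\inf_{\omega\in\cK}d(\psi\circ\Xi_g,\omega\circ\Xi_g)$ is continuous,
being the infimum of an equicontinuous family. It vanishes when $\psi\in\cK$.
The elements of $\cK$ are invariant under $\sigma_x$ and $S_i$, so \eqref{Xi}
gives
\begin{equation}
\Delta_n(\Omega,g)=F\big(\theta^ng,\ \Omega\circ\sigma_n\circ\Xi^{-1}_{\theta^ng}\big).
\label{DF}
\end{equation}

{\it Proof of Theorem \ref{thm2}.\ } For $\Omega=\omega\circ\Xi_g$, the average
in the theorem is the integral of $F$ against
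$\frac1N\sum_{n<N}\delta_{\Theta^n(g,\omega)}$. Let $N\to\infty$, with $\omega$
depending on $N$ and $e(\omega)\le E$, and let $\Q$ be a limit point of these
measures. Conservation and lower semicontinuity of the energy give
$e(\E\psi)\le E$. The other hypotheses of Lemma \ref{lem} hold by construction,
so $\int F\,\dd\Q=0$. The theorem follows by compactness. \qed

\medskip
{\it Proof of Theorem \ref{thm3}.\ } Put
\begin{equation}
\psi_{n,t}=\Omega_t\circ\sigma_n\circ\Xi^{-1}_{\theta^ng^N}
=\Omega_0\circ\sigma_n\circ\Xi^{-1}_{\theta^ng^N}\circ\sigma_{-t}.
\label{psint}
\end{equation}
By \eqref{DF}, the left side of \eqref{app} is the integral of $F$ against the
law of $(\theta^ng^N,\psi_{n,t})$, for uniformly distributed $n$ and $t$. Let
$\Q$ be a limit point of these laws as $N,T\to\infty$, with any admissible
vectors $\Psi$. We have $\psi_{n,t+s}=\psi_{n,t}\circ\sigma_{-s}$ and
$\psi_{n+1,t}=\psi_{n,t}\circ S_{g_n}\circ\sigma_1$. So $\Q$ has the marginal
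and the invariances required in Lemma \ref{lem}. As above, it suffices to show
that $e(\E\psi)<\infty$.

Let $A\ge0$ be one of the operators in the supremum \eqref{energy}. As quadratic
forms,
\begin{equation}
\int_\R\sigma_x(A)\,\dd x=\dd\Gamma\big(2\pi|\hat f_+|^2+2\pi|\hat f_-|^2\big)\le H_0.
\label{AH}
\end{equation}
Given $\delta'>0$, choose $A'\in\fA([-\ell,\ell])$ with $\|A-A'\|\le\delta'$.
Let $K=\lceil T/2\epsilon\rceil\ge T$, and let $J$ be a residue class modulo
$2K$ in $\{0,\dots,N-1\}$. Let $g'$ be the array which equals $g^N$ on the
blocks $\{n-K,\dots,n-1\}$, $n\in J$, and $0$ elsewhere. Let $H'$ be its
Hamiltonian and $\Phi=\e^{-\ii TH'}\Psi$. Conservation of $H'$ gives
\[
\scp{\Phi}{H_0\Phi}\le E'(N+T),\qquad E'=E+2\max_i\|V_i\|.
\]
For $n\in J$ and $\ell\le t\le T-\ell$, we use part (b) of Proposition
\ref{prop2}, then \eqref{Xi} and part (a), to get
\[
\Xi^{-1}_{\theta^ng^N}(\sigma_{-t}(A'))=\Xi^{-1}_{\theta^ng'}(\sigma_{-t}(A'))
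=\alpha^T_{\theta^ng'}(\sigma_{T-t}(A')).
\]
Thus $\psi_{n,t}(A')=\scp{\Phi}{\sigma_{n+T-t}(A')\Phi}$. The intervals
$[n,n+T]$, $n\in J$, are disjoint, so \eqref{AH} yields
\[
\sum_{n\in J}\int_0^T\psi_{n,t}(A)\,\dd t\le E'(N+T)+|J|\,\big(2\delta'T+2\ell\|A\|\big).
\]
There are $\min(N,2K)$ classes $J$, and
$\min(N,2K)(N+T)\le(3+1/\epsilon)NT$ for $T\ge1$. We sum over $J$, divide by
$NT$, pass to the limit and let $\delta'\to0$. The result is
$\E\psi(A)\le(3+1/\epsilon)E'$, uniformly in $A$. \qed

\subsection{Proof of Proposition \ref{prop1}}

Let $V$ be one of the $V_i$ and $\eta=\max_i\eta(V_i)$. Put
$\Gamma_{s,t}=\tau^{-s}\circ\tau_V^{s-t}\circ\tau^t$. Then
$\Gamma_{s,t}\Gamma_{t,r}=\Gamma_{s,r}$,
$\sigma_x\Gamma_{s,t}\sigma_{-x}=\Gamma_{s+x,t+x}$, and
\begin{equation}
\partial_s\Gamma_{s,t}(A)=\ii[\sigma_s(V),\Gamma_{s,t}(A)],\qquad
\partial_t\Gamma_{s,t}(A)=-\ii\,\Gamma_{s,t}([\sigma_t(V),A]).
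\label{ode}
\end{equation}
Hence $\Gamma_{s,t}$ is implemented by a gauge invariant unitary in
\begin{equation}
\fA\big([\min(s,t)+\epsilon,\ \max(s,t)+1-\epsilon]\big).
\label{supp}
\end{equation}

{\it Commutator estimate.\ } Fix $\kappa>0$ with $\eta\e^\kappa<1$. A {\it weight}
is a positive function with $w(x)\le\e^{\kappa|x-y|}w(y)$. For homogeneous $B$
set
\[
D_x(B)=\sup\big\{\|[a^\#(f),B]\|:\ f\in L^2([x,x+1]),\ \|f\|\le1\big\},\qquad
\|B\|_w=\sup_x\frac{D_x(B)}{w(x)}.
\]
Let $f$ be as in this definition. The commutator $[\sigma_r(V),a^\#(f)]$
vanishes for $|r-x|\ge1$. Otherwise it is a sum which contains, for each
$\alpha$, $d_\alpha$ products of $d_\alpha-1$ factors $\sigma_r(c_{\alpha,i})$,
with coefficients of modulus at most $|v_\alpha|$. We integrate the second
equation in \eqref{ode} with $A=a^\#(f)$, take the commutator with $B$, and use
the Leibniz rule. Since $\|[\Gamma_{s,t}(A),B]\|=\|[A,\Gamma_{t,s}(B)]\|$, we
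get
\begin{equation}
D_x(\Gamma_{t,s}(B))\le D_x(B)+\eta\int_ID_r(\Gamma_{r,s}(B))\,\dd r,
\label{volt}
\end{equation}
where $I$ is the set of $r$ between $s$ and $t$ with $|r-x|\le1$. Let
$M<\infty$ be the supremum of $D_r(\Gamma_{r,s}(B))/w(r)$ over $r$ between $s$
and $t$. When $x=t$, the set $I$ has length at most $1$. Applying this at all
intermediate times gives $M\le\|B\|_w+\eta\e^\kappa M$. We insert the resulting
bound on $M$ into \eqref{volt} and obtain, for all $s,t$,
\begin{equation}
\|\Gamma_{t,s}(B)\|_w\le C_0\|B\|_w,\qquad
C_0=1+\frac{2\eta\e^\kappa}{1-\eta\e^\kappa}.
\label{LR}
\end{equation}

{\it Existence of the limits.\ } Let $A$ be local and homogeneous, and take
$w(x)=\e^{-\kappa|x|}$. By \eqref{LR}, the two derivatives in \eqref{ode} are
$O(\e^{-\kappa|s|})$ and $O(\e^{-\kappa|t|})$, each uniformly in the other
variable. So $\Gamma_{s,t}$ extends continuously to $s,t\in[-\infty,\infty]$.
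The composition law persists, hence all the limits are automorphisms. The bound
\eqref{LR} and the covariance persist as well. In particular
$S=\Gamma_{\infty,-\infty}$ commutes with translations and gauge
transformations. For $t\ge-\infty$ we have
\begin{equation}
\Gamma_{\pm\infty,0}\circ\tau_V^s=\tau^s\circ\Gamma_{\pm\infty,0},\qquad
\Gamma_{\infty,t}(A)=A+\ii\int_t^\infty\Gamma_{\infty,r}([\sigma_r(V),A])\,\dd r,
\label{duh}
\end{equation}
the second formula being valid whenever the integral converges absolutely.

\smallskip
{\it Proof of \eqref{cone}.\ } By linearity, multiplicativity and density we may
take $A=a(f)$, with $f$ a unit vector in $L^2([x,x+1])$. Let $Y$ be homogeneous,
of norm one, and localized outside $[-L,L]$. For
$w(y)=\min(1,\e^{\kappa(|y|-L+1)})$ we have $\|Y\|_w\le2$. Hence \eqref{LR} gives
\begin{equation}
\|[R(A),Y]\|=\|[A,R^{-1}(Y)]\|\le2C_0^N\e^{\kappa(|x|-L+1)}.
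\label{RY}
\end{equation}
Let $(\gamma_j)$ be a Majorana family generating $\fA(\R\setminus[-L,L])$. On
odd elements, the map $X\mapsto\frac12(X-\gamma_jX\gamma_j)$ deletes the
Majorana monomials containing $\gamma_j$ and fixes the others. Composing the
first $m$ of these maps and letting $m\to\infty$, we send $X=R(A)$ to an element
of $\fA([-L,L])$. Each composition is an average of operators $\pm Y^*XY$, where
$Y$ is a product of the $\gamma_j$ and the sign is its parity, and
$\|X\mp Y^*XY\|=\|[X,Y]\|$. So the distance of $R(A)$ from $\fA([-L,L])$ is at
most the right side of \eqref{RY}. Take $L=vN$ with $\kappa v>\log C_0$. Since
$\fA_2$ is generated by two copies of $\fA$, \eqref{cone} also holds on $\fA_2$.

\smallskip
{\it Conservation of energy.\ } Let $\rho,\rho'$ be the symbols of $\omega$ and
$\omega\circ S$, and put $\omega_+=\omega\circ\Gamma_{\infty,0}$. Let
$\delta_\phi$ be the $*$--derivation with $\delta_\phi(a^*(h))=a^*(\ii\phi h)$.
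For $A=a^*(f)a(f)$ with $\hat f\in C_c^\infty$, and $\phi=2\pi|\hat f|^2$, we
have $\ii\int[\sigma_r(A),V]\,\dd r=\delta_\phi(V)$. Thus \eqref{duh} and the
translation invariance of $\omega$ give
\begin{equation}
\frac1{2\pi}\int\phi\,(\rho'-\rho)\,\dd k=-\omega_+(\delta_\phi(V)).
\label{flux}
\end{equation}
By taking differences, this holds for all real $\phi\in C_c^\infty$. Choose
$\phi(k)=k\chi(k/\Lambda)$, where $\chi\in C_c^\infty$ decreases in $|k|$ and
$\chi(0)=1$, and let $\Lambda\to\infty$. The form factors are smooth, so
$\delta_\phi(V)$ converges in norm to
$\partial_t\tau^t(V)|_{t=0}=\partial_t\tau_V^t(V)|_{t=0}$. The state $\omega_+$
is $\tau_V$--invariant by \eqref{duh}, so the right side of \eqref{flux} tends
to $0$. By monotone convergence,
$\frac1{2\pi}\int\phi\,(\rho-1_{k<0})\,\dd k\to e(\omega)$, and likewise for
$\rho'$. Hence $e(\omega\circ S)=e(\omega)$. \qed

\subsection{Proof of Proposition \ref{prop2}}

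Let $W_n^\pm=\Gamma_{\pm\infty,n}$, constructed with $V=V_{g_n}$. Both
automorphisms intertwine the dynamics perturbed by $\sigma_n(V_{g_n})$ with
$\tau$, and $S_{g_n}=W_n^+(W_n^-)^{-1}$. By \eqref{supp}, $W_n^+$ acts trivially
to the left of $n+\epsilon$ and preserves the algebra to the right of this
point. Similarly, $W_n^-$ acts only to the left of $n+1-\epsilon$. Put
\[
\Xi_N^+=W_0^+W_1^+\cdots W_{N-1}^+,\qquad
\Xi_N^-=W_{-1}^-W_{-2}^-\cdots W_{-N}^-.
\]
If an automorphism $W$ satisfies $W\tau_B^t=\tau^tW$, then
$W\tau^t_{B+B'}=\tau^t_{W(B')}W$. So $W_n^+$ removes the impurity $n$ from a
finite array in which it is the rightmost one, and $W_n^-$ removes it if it is
the leftmost one. Consequently $\Xi_N^-\Xi_N^+$ intertwines the dynamics with
impurities $-N\le n<N$ with $\tau$.

For local $A$, the sequences $\Xi_N^\pm(A)$ are eventually constant. We show the
same for the inverses. If $A\in\fA([-L,\infty))$, then $[\sigma_t(V),A]=0$ for
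$t\le-L-1+\epsilon$. By \eqref{ode}, $(W_n^-)^{-1}(A)=\Gamma_{n,t}(A)$ with
$t=\min(n,-L-1+\epsilon)$. By \eqref{supp}, this element lies in
$\fA([-L-1+2\epsilon,\infty))$. For $L=2\epsilon K$ it follows that
\[
(\Xi_K^-)^{-1}(A)\in\fA([-K,\infty)),
\]
and all $W_n^-$ with $n<-K$ act trivially on this algebra. The argument for
$\Xi^+_N$ is the mirror image.

Hence $\Xi_N^\pm$ converge to automorphisms $\Xi_g^\pm$, and their inverses
converge too. The dynamics therefore converge, and $\Xi_g=\Xi_g^-\Xi_g^+$
satisfies the first relation in \eqref{Xi}. For local $A$, $\Xi_g(A)$ depends on
finitely many labels, which gives continuity in $g$. The statement about
$\fA([-\epsilon,\epsilon])$ and part (a) follow from the localization of the
$W_n^\pm$. Part (b) follows from the last display. Finally, since $W_0^+$
commutes with $\Xi_g^-$,
\[
\sigma_1\Xi_{\theta g}\sigma_{-1}=W_0^-\,\Xi_g^-\,(W_0^+)^{-1}\,\Xi_g^+=S_{g_0}^{-1}\Xi_g.
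\]
This is the second relation in \eqref{Xi}. \qed

\subsection{Proof of Proposition \ref{prop3}}

We treat $\fA$. For $\fA_2$ one applies the same construction to each copy. The
Fermi sea has infinite entropy in every interval, so we first embed the gas in a
system whose cells have finite entropy.

\smallskip
{\it The embedding.\ } Take a unit vector $u\in C_c^\infty(\R)$ and put
$\phi(k)=\int_{-\infty}^k|\hat u|^2$. Both $\phi$ and $1-\phi$ are entire
functions of exponential type, bounded and nonnegative on $\R$. Every such
function is, on $\R$, the squared modulus of an entire function of exponential
type \cite[Section 7.5]{B}. So $\phi=|p|^2$ and $1-\phi=|q|^2$. By the
Paley--Wiener theorem, the multipliers $p,q$ enlarge the convex hull of a
support by at most a fixed integer $\ell_0$ on each side. The maps
\[
J_1f=(\bar pf,-qf),\qquad J_2f=(\bar qf,pf)
\]
are isometries of $\fh$ into $\fh\oplus\fh$ with orthogonal ranges. They commute
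with translations, and $(f,0)=J_1pf+J_2qf$.

Put $u_{x,m}(y)=1_{[x,x+1]}(y)\e^{2\pi\ii my}$ for $x,m\in\Z$. We call the
vectors $J_iu_{x,m}$, with $i=1,2$ and $m\in\Z$, the modes of the cell $x$. For
integer $L$, the algebra $\fA([-L,L])$ of the first summand is contained in the
algebra generated by $2(L+\ell_0)$ consecutive cells.

We extend each beam to $\fh\oplus\fh$ by taking its graded product with the
quasi--free state of symbol $1_{k>0}$. This extension is affine and translation
invariant, and we keep the same notation for it. Let $\rho$ be the symbol of
$\E\omega$. In the extension of $\E\omega$, the probability that
$J_1u_{x,m}$ is occupied, and the probability that $J_2u_{x,m}$ is empty, are
$\pi_{i,m}=\int\rho_i|\hat u_{0,m}|^2\,\dd k$, where
\[
\rho_1=\phi\rho+(1-\phi)1_{k>0},\qquad\rho_2=(1-\phi)(1-\rho)+\phi1_{k<0}.
\]
The energy bound and the rapid convergence of $\phi$ at $\pm\infty$ give
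$\int(1+|k|)\rho_i\,\dd k<\infty$. Moreover
$|\hat u_{0,m}(k)|^2\le C(1+|k-2\pi m|)^{-2}$. Hence
$\sum_m|m|^{1/2}\pi_{i,m}<\infty$. The binary entropy satisfies
$h(\pi)\le w\pi+\e^{-w}$ for all $w\ge0$. Taking $w=|m|^{1/2}$ we find
\begin{equation}
\varepsilon_M:=\sum_{i=1,2}\ \sum_{|m|>M}h(\pi_{i,m})\longrightarrow0,\qquad M\to\infty.
\label{tail}
\end{equation}

{\it Entropy estimates.\ } Let $X(L,M)$ be the set of modes with $|m|\le M$ in
$L$ consecutive cells. For a finite set $X$ of modes, let $\Ent_X$ be the von
Neumann entropy of the restriction to the matrix algebra they generate, let
$\|\cdot\|_X$ be the norm of this restriction, and put
\[
I(X)=\Ent_X(\E\omega)-\E\,\Ent_X(\omega).
\]
The difference $\E\,\Ent_X(\omega_j)-\E\,\Ent_X(\omega_{j+1})$ is the mean
relative entropy of $\omega_{j+1}$ with respect to $\omega_j$ on $X$. Pinsker's
inequality and concavity of the entropy thus give
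\begin{equation}
\sum_{j\ge0}\E\,\|\omega_{j+1}-\omega_j\|_X^2\le2I(X).
\label{pinsker}
\end{equation}

Let $M'\ge M$. By a Jordan--Wigner transformation, the algebra of $X(L,M')$ is
the tensor product of that of $X(L,M)$ with one qubit for each further mode. The
occupation number of such a mode is a projection on its qubit. So these qubits
have entropy at most $L\varepsilon_M$ in the state $\E\omega$, and, by
concavity, mean entropy at most $L\varepsilon_M$ in the state $\omega$.
Subadditivity and the Araki--Lieb inequality give
\begin{equation}
I(X(L,M'))\le I(X(L,M))+2L\varepsilon_M.
\label{UV}
\end{equation}

We claim that $I(X(L,M))=o(L)$ for fixed $M$. Write $\Ent_L=\Ent_{X(L,M)}$. For
even translation invariant states this is subadditive in $L$ \cite{AM}, so
$\E\,\Ent_L(\omega)/L$ has a limit $s$. Fix $\ell$. By partitioning the state
space of $X(\ell,M)$ into finitely many small sets, we obtain a random variable
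$Z$ with $z<\infty$ values such that
$\Ent_\ell(\E[\omega|Z])\le\Ent_\ell(\omega)+1$. Then
\[
\Ent_L(\E\omega)\le\log z+\E\,\Ent_L(\E[\omega|Z])
\le\frac L\ell\big(\E\,\Ent_\ell(\omega)+1\big)+O(1)
\]
as $L\to\infty$. Letting $\ell\to\infty$ afterwards, we get
$\limsup\Ent_L(\E\omega)/L\le s$, which proves the claim.

Now combine \eqref{pinsker} and \eqref{UV} for $2(L+\ell_0)$ cells and let
$M'\to\infty$. The norms increase to the norm on the full algebra of these
cells, which dominates $\|\cdot\|_L$. Therefore
\[
\limsup_{L\to\infty}\frac1L\sum_j\E\,\|\omega_{j+1}-\omega_j\|_L^2\le8\varepsilon_M.
\]
The proposition follows from \eqref{tail}. \qed

\subsection{Proof of Proposition \ref{prop4}}

Let $\cF_j$ be generated by the labels $g_i$ with $i<j$, and put
$\omega_j=\E[\omega^g|\cF_j]$. The automorphism $R_j=S_g^{(j)}$ of \eqref{Sn} is
$\cF_j$--measurable, and $\omega^g\circ R_j=\omega^{\theta^jg}$. Fix $A$ with
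$\|A\|\le1$. By shift invariance of $\Pb$, the number
\[
\delta^2=\E\,\big|(\omega_{j+1}-\omega_j)(R_j(A))\big|^2
\]
does not depend on $j\ge0$. By \eqref{cone} there are $\varepsilon_N\to0$ such
that, for all $j<N$,
\[
\big|(\omega_{j+1}-\omega_j)(R_j(A))\big|
\le(1+\varepsilon_N)\|\omega_{j+1}-\omega_j\|_{vN}+2\varepsilon_N.
\]
We square this, take expectations and average over $j<N$. Proposition
\ref{prop3} shows that $\delta=0$. Since $A$ is arbitrary and $R_j$ is onto, we
get $\omega_{j+1}=\omega_j$ for all $j\ge0$. By martingale convergence
$\omega^g=\omega_0$. Thus $\omega^g$ is almost surely a function of
$(g_i)_{i<0}$.

We repeat the argument with $\cF_j$ generated by the $g_i$ with $i\ge-j$, and
with $R_j=S_{g_{-1}}^{-1}\circ\cdots\circ S_{g_{-j}}^{-1}$. Now
$\omega^g\circ R_j=\omega^{\theta^{-j}g}$, and we find that $\omega^g$ is also a
function of $(g_i)_{i\ge0}$. The two families of labels are independent, so
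$\omega^g$ is almost surely a constant $\omega$. The covariance relation becomes
$\omega=\omega\circ S_{g_0}$, and $g_0$ takes the values $1$ and $2$ with
positive probability. \qed

\subsection{Proof of Proposition \ref{prop5}}

The group $\R\times\Z$ acts by $\zeta_z=\sigma_xS_1^m$, where $z=(x,m)$. We have
$\zeta_z(a^*(f))=a^*(\chi_k(z)f)$, with the characters
$\chi_k(z)=\e^{-\ii kx+\ii m\vartheta(k)}$. It suffices to show that an extremal
$\zeta$--invariant state $\omega$ is gauge invariant and quasi--free.

Let $\Psi$ be its GNS vector. Each function $z\mapsto\omega(X\zeta_z(Y))$ is the
Fourier transform of a complex measure on the dual group. By extremality, this
measure has mass $\omega(X)\omega(Y)$ at the trivial character $1$. Let
\[
\Sigma=\{\chi_k:k\in\R\}\cup\{\bar\chi_k:k\in\R\}.
\]

{\it Absence of resonances.\ } Let $\chi(z)=\e^{-\ii px+\ii mb}$ be a character.
Suppose that $\chi\chi_k$ is of the form $\chi_{k'}$ for a set of $k$ of
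positive measure. Then $\vartheta(k+p)-\vartheta(k)=b$ modulo $2\pi$ on this
set. By analyticity and decay, the left side vanishes identically. As
$\vartheta$ is not periodic, $p=0$ and $\chi=1$. If instead $\chi\chi_k$ is of
the form $\bar\chi_{k'}$ on a set of positive measure, the same reasoning gives
$\vartheta(k)+\vartheta(-p-k)\equiv0$. This is impossible, since
$\vartheta\not\equiv0$ has one sign. Hence, for $\chi\ne1$, both $\chi\chi_k$
and $\chi\bar\chi_k$ lie outside $\Sigma$ for almost every $k$.

For fields $c,c'$, the scalar function $[c,\zeta_z(c')]$ is the Fourier transform
of a measure $\lambda$ on $\Sigma$ which has an integrable density in $k$ on
each branch. For any complex measure $\nu$, the convolution $\lambda*\nu$ has no
atoms, and by the previous paragraph
\begin{equation}
(\lambda*\nu)(\Sigma)=\int\lambda(\chi^{-1}\Sigma)\,\dd\nu(\chi)=\lambda(\Sigma)\,\nu(\{1\}).
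\label{conv}
\end{equation}
The function $[c^*,\zeta_z(c)]=\omega(c^*\zeta_z(c))+\omega(\zeta_z(c)c^*)$ is a
sum of two positive definite functions. So its measure dominates the spectral
measure of $c\Psi$, and $c\Psi$ lies in the spectral subspace of $\Sigma$. For
the same reason, the spectral measures of $a^*(f)\Psi$ and $a(f')\Psi$ have
densities on different branches. They are mutually singular by the previous
paragraph, so $\omega(a(f)a(f'))=0$.

\smallskip
{\it Wick's rule.\ } Let $B$ be an odd polynomial in a finite Majorana family.
Put $\partial_iB=\frac12[\gamma_i,B]$ and
$B_0=B-\sum_i\omega(\partial_iB)\gamma_i$, so that $\omega(\partial_iB_0)=0$. We
reorder $\zeta_z(B_0)B_0^*$ with the anticommutation relations. Both factors are
odd, so the term without contractions cancels $B_0^*\zeta_z(B_0)$. We obtain
\[
[B_0^*,\zeta_z(B_0)]=\sum_{i,j}[\gamma_i,\zeta_z(\gamma_j)]\
\partial_i(B_0^*)\,\zeta_z(\partial_jB_0)+\cdots.
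\]
The dots stand for finitely many terms $X\zeta_z(Y)$, each multiplied by two or
more scalars $[\gamma_i,\zeta_z(\gamma_j)]$. Apply $\omega$, and compute the
mass of $\Sigma$ by \eqref{conv}. The displayed terms contribute zero because
$\omega(\partial_jB_0)=0$. The others contribute zero because a second
contraction removes all atoms.

The measure of the left side dominates the spectral measure of $B_0\Psi$. So
$B_0\Psi$ is orthogonal to the spectral subspace of $\Sigma$, and
$\omega(cB_0)=0$ for every field $c$. For $B=c_1\cdots c_n$, $n$ odd, this reads
\[
\omega(c\,c_1\cdots c_n)=\sum_{j=1}^n(-1)^{j-1}\omega(cc_j)\,
\omega(c_1\cdots c_{j-1}c_{j+1}\cdots c_n).
\]
Thus $\omega$ is quasi--free. It is gauge invariant since
$\omega(a(f)a(f'))=0$. \qed

\subsection{Proof of Proposition \ref{prop6}}

By Proposition \ref{prop5}, the beam is a mixture of states $\omega_\rho$, almost
all of finite energy. This mixture is its unique extremal decomposition, so it
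is preserved by $S=S_2$. It therefore suffices to prove the following statement:
{\it if $\omega=\omega_\rho$ has finite energy and $\omega\circ S=\omega_{\rho'}$
for some $\rho'$, then $\omega$ is one of the states $\omega_{\beta,\mu}$.}

Write $\rho^\perp=1-\rho$ and $\partial_c=[c,\cdot]$. For a field $c$, define
$c^L$ linearly by $a^*(f)^L=a^*(\rho f)$ and $a(f)^L=a(\rho^\perp f)$, and put
$c^R=c-c^L$. For odd $Y$, Wick's rule says that
\begin{equation}
\omega(cY)=\omega(\partial_{c^L}Y),\qquad\omega(Yc)=\omega(\partial_{c^R}Y).
\label{wick}
\end{equation}
Let $b(f)=S(a^*(f))$. The same rule for $\omega_{\rho'}$ gives
$\omega_{\rho'}(a^*({\rho'}^\perp f)Y)=\omega_{\rho'}(Ya^*(\rho'f))$. Since $S$
is onto,
\begin{equation}
\omega\big(b({\rho'}^\perp f)\,Y\big)=\omega\big(Y\,b(\rho'f)\big)
\quad\mbox{for all odd }Y\in\fA.
\label{kms}
\end{equation}
For the Gaussian $\phi(x)=\e^{-x^2}$, the bound \eqref{LR} with
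$w(x)=\e^{-\kappa|x|}$ gives
\begin{equation}
\|[a^\#(\phi_y),b(\phi_x)]\|\le C\e^{-\kappa|x-y|}.
\label{decay}
\end{equation}

{\it Step 1: $\rho'=\rho$.\ } By translation invariance,
$\omega([a(f'),b(f)])=\scp{f'}{sf}$ for a bounded multiplier $s$. By
\eqref{decay}, $s|\hat\phi|^2$ is real analytic, and so is $s$. For
$f(x)=\e^{\ii\Lambda x}\phi(x)$, formula \eqref{duh} and the Riemann--Lebesgue
lemma give $\|b(f)-a^*(f)\|\to0$ as $\Lambda\to\infty$. So $s\not\equiv0$, and
hence $s\ne0$ almost everywhere. Taking $Y=a(f')$ in \eqref{kms} and using
\eqref{wick}, we get $s\rho{\rho'}^\perp=s\rho^\perp\rho'$. Thus $\rho'=\rho$.

\smallskip
{\it Step 2: the first nonlinear term.\ } Put $b_0(f)=b(f)-a^*(sf)$. This is not
identically zero, because $S$ is not elastic. By \eqref{wick}, relation
\eqref{kms} also holds with $b_0$ in place of $b$.

Call the numbers $\omega(\partial_{c_1}\cdots\partial_{c_m}B)$ the coefficients
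of order $m$ of a homogeneous element $B$. Induction on $m$, using \eqref{wick}
and the Leibniz rule, shows that
\begin{equation}
\omega(c_1\cdots c_i\,B\,c_{i+1}\cdots c_m)
=\pm\,\omega\big(\partial_{c_1^L}\cdots\partial_{c_i^L}
\partial_{c_{i+1}^R}\cdots\partial_{c_m^R}B\big)+\cdots.
\label{coef}
\end{equation}
The sign does not depend on the fields, and the dots are a linear combination of
coefficients of lower order. If all coefficients vanish, then $B$ vanishes in
the GNS representation, and $B=0$ because $\fA$ is simple.

So there is a smallest order $m$ at which some $b_0(f)$ has a nonzero
coefficient. By gauge invariance $m=2j-1$, and $j\ge2$ by the definition of $s$.
The $\partial_c$ anticommute, so the bounded form
\[
R(f_1,\dots,f_{2j})=\omega\big(\partial_{a^*(f_2)}\cdots\partial_{a^*(f_j)}\,
\partial_{a(f_{j+1})}\cdots\partial_{a(f_{2j})}\,b_0(f_1)\big)
\]
is not zero. We use \eqref{kms} for $b_0$, with
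$Y=a^*(f_2)\cdots a^*(f_j)a(f_{j+1})\cdots a(f_{2j})$. The lower order terms in
\eqref{coef} vanish, and we obtain
\begin{equation}
R(\rho^\perp f_1,\dots,\rho^\perp f_j,\rho f_{j+1},\dots,\rho f_{2j})
=\pm R(\rho f_1,\dots,\rho f_j,\rho^\perp f_{j+1},\dots,\rho^\perp f_{2j}).
\label{RR}
\end{equation}

{\it Step 3: detailed balance.\ } As $m\ge3$, we may replace $b_0$ by $b$ in $R$.
The function $R(\phi_{x_1},\dots,\phi_{x_{2j}})$ depends only on the differences
$x_i-x_1$. It decays exponentially in the largest of them, as we see by moving
the corresponding derivative to the right and using \eqref{decay}. Its Fourier
transform is therefore real analytic. Each $f$ with $\hat f\in C_c^\infty$ is
the convolution of $\phi$ with a Schwartz function. For such functions we get
\begin{equation}
R(f_1,\dots,f_{2j})=\int_\Pi G(k)\prod_{i=1}^j\hat f_i(k_i)\,
\overline{\hat f_{j+i}(k_{j+i})}\ \dd k,
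\label{kernel}
\end{equation}
where $\Pi$ is the hyperplane $k_1+\cdots+k_j=k_{j+1}+\cdots+k_{2j}$ and $G$ is
real analytic on $\Pi$. By dominated convergence, \eqref{kernel} extends to
bounded $\hat f_i$ of compact support. Since $R\ne0$, we have $G\ne0$ almost
everywhere. We insert \eqref{kernel} into \eqref{RR}, divide the resulting
identity of kernels by $G$, and take absolute values. With $k_{j+i}=k_i+q_i$ and
\[
u_q(k)=\rho^\perp(k)\rho(k+q),\qquad v_q(k)=\rho(k)\rho^\perp(k+q),
\]
the result is
\begin{equation}
\prod_{i=1}^ju_{q_i}(k_i)=\prod_{i=1}^jv_{q_i}(k_i)
\quad\mbox{for almost all $k_i,q_i$ with }q_1+\cdots+q_j=0.
\label{db}
\end{equation}

{\it Step 4: solution of \eqref{db}.\ } Finite energy implies that
$\rho-1_{k<0}$ is integrable. Hence $q\mapsto u_q$ and $q\mapsto v_q$ are
continuous with values in $L^1$, and
\[
v_q(k)-u_q(k)=\rho(k)-\rho(k+q),\qquad\int(v_q-u_q)\,\dd k=q.
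\]
In particular, for $q<0$ the function $u_q$ is positive on a set of positive
measure. In \eqref{db} take $q_1=q>0$ and $q_2,\dots,q_j<0$, and choose
$k_2,\dots,k_j$ with $u_{q_i}(k_i)>0$. By Fubini's theorem, for almost every
$q>0$ there is a constant $t_q\ge0$ such that
\begin{equation}
u_q=t_qv_q\quad\mbox{almost everywhere}.
\label{uv}
\end{equation}
Integration gives $t_q=\int u_q/(q+\int u_q)<1$. By continuity, \eqref{uv} holds
for all $q>0$. Thus $u_q\le v_q$, and we may take $\rho$ to be nonincreasing.

If $\rho\in\{0,1\}$ almost everywhere, then $\rho=1_{k<\mu}$ for some
$\mu\in\R$. Otherwise, let $I$ be the maximal open interval on which
$0<\rho<1$. For $0<q<|I|$ we have $t_q>0$. If $I$ had a finite endpoint, we
would have $u_q(k)=0<v_q(k)$ whenever this endpoint lies strictly between $k$
and $k+q$. This contradicts \eqref{uv}, so $I=\R$. Now \eqref{uv} says that the
increment of $\log(\rho^\perp/\rho)$ over $[k,k+q]$ equals $-\log t_q>0$ for
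almost every $k$. This function is locally bounded, and its distributional
derivative is translation invariant. Hence it equals $\beta(k-\mu)$ with
$\beta>0$, and $\omega=\omega_{\beta,\mu}$. \qed

\subsection{Proof of Theorem \ref{thm4}}

We have $\eta(V_1)=2|\lambda_1|$ and $\eta(V_2)=12|\lambda_2|$, so (A) holds.
Both impurities have the form $V=\lambda X^*X$, with $X^*=a^*(\varphi)$ or
$X^*=a^*(\varphi_1)a^*(\varphi_2)$. We compute in the ordinary Fock
representation, with empty state $\Psi_0$ and total momentum $P$. Since
$V\Psi_0=0$, the unitaries implementing $\Gamma_{s,t}$ fix $\Psi_0$. Hence
$\Gamma_{\infty,t}(A)\Psi_0$ depends only on $A\Psi_0$.

Put $\Phi=X^*\Psi_0$, $\xi=\Gamma_{\infty,0}(X^*)\Psi_0$ and
\[
D(k)=\int_0^1\scp{\e^{-\ii rP}\Phi}{\Phi}\,\e^{-\ii kr}\,\dd r.
\]
The function $D$ is entire, $|D|\le1$ on $\R$, and $D\to0$ at $\pm\infty$. The
scalar product in the integrand vanishes for $|r|\ge1$. So ${\rm Re}\,D/\pi$ is
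the density of the spectral measure of $P$ in the unit vector $\Phi$; it is
nonnegative and not identically zero. We have
\[
[\sigma_r(V),X^*]\Psi_0=\lambda\scp{\e^{-\ii rP}\Phi}{\Phi}\,\sigma_r(X^*)\Psi_0.
\]
Formula \eqref{duh}, with $t=0$ and $t=-\infty$, therefore gives
\[
\xi=\Phi+\ii\lambda D(P)\xi,\qquad
S(X^*)\Psi_0=\Phi+2\ii\lambda\,{\rm Re}\,D(P)\,\xi.
\]
Solving for $\xi$, we find
\begin{equation}
S(X^*)\Psi_0=\e^{\ii\vartheta(P)}\Phi,\qquad\vartheta=-2\arg(1-\ii\lambda D).
\label{phase}
\end{equation}
The number $1-\ii\lambda D$ has positive real part and imaginary part
$-\lambda\,{\rm Re}\,D$. So $\vartheta$ is real analytic, takes values in
$(-\pi,\pi)$, tends to $0$ at $\pm\infty$, and has the sign of $\lambda$ except
at the zeros of ${\rm Re}\,D$.

The impurity $V_1$ is quadratic, so $S_1$ is a gauge invariant Bogoliubov
automorphism. It commutes with translations and is thus elastic. Since
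$\hat\varphi\ne0$ almost everywhere, \eqref{phase} identifies its multiplier as
$\e^{\ii\vartheta}$.

The impurity $V_2$ annihilates all one--particle vectors, so
$S_2(a^*(f))\Psi_0=a^*(f)\Psi_0$. If $S_2$ were elastic, it would therefore be
the identity. This contradicts \eqref{phase}. Hence (E) holds. \qed

\end{document}
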